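\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Ruzsa--Szemer\'edi theorem for every odd cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $l\ge 2$ there is $c>0$ such that a $C_{2l+1}$-free graph on $n$ vertices contains $O(n^{1+1/l}/\log^c n)$ edge-disjoint triangles. Consequently, for $r\ge3$, an $r$-uniform hypergraph of girth at least $2l+2$ has $o(n^{1+1/l})$ hyperedges, so the order of magnitude in Erd\H os's girth conjecture is never attained by hypergraphs. This was known for $l=1$ (Ruzsa and Szemer\'edi) and $l=2$ (Conlon, Fox, Sudakov and Zhao). We also show that the bound $ex(n,K_r,kC_{2l+1})=O(n^{1+1/l})$ of Gerbner, Methuku and Vizer is not sharp for $r\ge k+l+1$. This threshold is best possible whenever the girth conjecture holds for graphs.
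\end{abstract}

\noindent{\bf Keywords:} generalized Tur\'an numbers, hypergraph girth, removal lemma, disjoint copies

\noindent{\bf AMS Subj.\ Class.\ (2020)}: 05C35, 05C38, 05C65

\section{Introduction}

We write $C_l$ for the cycle of length $l$, $K_r$ for the complete graph on $r$ vertices, and $kF$ for the union of $k$ vertex-disjoint copies of a graph $F$. The \textit{generalized Tur\'an number} $ex(n,H,F)$, first studied systematically by Alon and Shikhelman \cite{AS}, is the largest number of copies of $H$ that an $n$-vertex graph without $F$ can have.

A \textit{Berge cycle} of length $t\ge2$ in a hypergraph consists of distinct vertices $v_1,\dots,v_t$ and distinct hyperedges $h_1,\dots,h_t$ with $v_i,v_{i+1}\in h_i$, where indices are taken modulo $t$. The \textit{girth} is the length of a shortest Berge cycle. Let $h_r(n,t)$ be the maximum number of hyperedges in an $n$-vertex $r$-uniform hypergraph of girth greater than $t$.

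Counting the vertices within distance $l$ of a given vertex yields the Moore bound
\begin{equation}\label{moore}
h_r(n,2l+1)=O(n^{1+1/l}).
\end{equation}
Erd\H os's \textit{girth conjecture} asserts that \eqref{moore} is sharp for graphs, that is, for $r=2$. It is true for $l=1,2,3,5$; see \cite{Ben,FSsurvey}. For $r\ge3$, the $(6,3)$-theorem of Ruzsa and Szemer\'edi \cite{RSz} says that \eqref{moore} is not sharp when $l=1$. The case $l=2$ was settled more than forty years later by a sparse regularity method.

\begin{thm}[Conlon, Fox, Sudakov, Zhao \cite{CFSZ}]\label{cfsz}
A $C_5$-free graph on $n$ vertices contains $o(n^{3/2})$ edge-disjoint triangles. Hence $h_r(n,5)=o(n^{3/2})$ for every $r\ge3$.
\end{thm}

For $l\ge3$ we are not aware of any improvement on the order of magnitude in \eqref{moore}. Our first result gives one for every $l$.

\begin{thm}\label{girth}
For every $l\ge2$ there is $c>0$ such that for every $r\ge3$ we have
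$$h_r(n,2l+1)=O\left(\frac{n^{1+1/l}}{\log^c n}\right).$$
\end{thm}

This also strengthens the case $l=2$, since the proof of Theorem \ref{cfsz} uses the graph removal lemma and inherits its tower-type bounds. Forbidding the last odd length is essential: Lazebnik and Verstra\"ete \cite{LV} proved that $h_3(n,4)=(1/6+o(1))n^{3/2}$. It has been conjectured (see \cite{SV}) that $h_r(n,2l+1)=n^{1+1/l-o(1)}$. Theorem \ref{girth} shows that the $o(1)$ can never be omitted when $r\geq 3$, but it does not decide the conjecture itself.

In fact it is enough to forbid a single cycle in a graph.

\begin{thm}\label{odd}
Let $g\ge3$ be odd and let $l\ge2$. There is $c>0$ such that every $C_{g+2l-2}$-free graph on $n$ vertices contains $O(n^{1+1/l}/\log^c n)$ edge-disjoint copies of $C_g$. In particular, a $C_{2l+1}$-free graph can be made triangle-free by deleting $O(n^{1+1/l}/\log^c n)$ edges.
\end{thm}

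The total number of triangles behaves differently. Bollob\'as and Gy\H ori \cite{BG} proved $ex(n,K_3,C_5)=\Theta(n^{3/2})$, and Cui, Gy\H ori, Zhang and Zhu \cite{CGZZ} recently found the asymptotics. Longer odd cycles were considered by Gy\H ori and Li \cite{GLi}. Building on a theorem of Gy\H ori and Lemons \cite{GLe}, Gerbner, Methuku and Vizer obtained a bound for larger cliques and disjoint cycles.

\begin{thm}[Gerbner, Methuku, Vizer \cite{GMV}]\label{gmv}
If $k\ge1$, $l\ge2$ and $r\ge k+2$, then $ex(n,K_r,kC_{2l+1})=O(n^{1+1/l})$.
\end{thm}

For $2\le r\le k+1$ this function is quadratic. We show that a second change occurs at $r=k+l+1$.

\begin{thm}\label{cliques}
Let $k\ge1$ and $l\ge2$.
\begin{enumerate}
\item[(a)] If $r\ge k+l+1$, then $ex(n,K_r,kC_{2l+1})=O(n^{1+1/l}/\log^c n)$ for some $c=c(l)>0$.
\item[(b)] If $k+2\le r\le k+l$ and the girth conjecture holds for $l$, in particular if $l\in\{2,3,5\}$, then $ex(n,K_r,kC_{2l+1})=\Theta(n^{1+1/l})$.
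\end{enumerate}
\end{thm}

All our upper bounds on graphs and hypergraphs follow from Theorem \ref{main} below. It is a removal lemma with polynomial bounds for $C_{2l}$-free graphs: many edge-disjoint short cycles force many longer cycles of the same parity.

\subsection*{General approach}

The proof in \cite{CFSZ} replaces a graph with few $4$-cycles by a dense model and applies the removal lemma to the model. This works because such a graph has few edges in unusually dense pairs of a vertex partition. We do not have this property for $C_{2l}$-free graphs when $l\geq 3$, and we use neither a dense model nor the removal lemma.

Suppose $G$ is a union of almost $n^{1+1/l}$ edge-disjoint triangles. As in \cite{CFSZ}, we look for a $C_{2l+1}$ through a vertex $v$ by counting edges between the ends of the paths of length $l$ starting at $v$. We partition the vertices into few classes so that this count hardly changes if the two paths start at independent random vertices of the class $U$ of $v$. The walks of length $l-1$ from a large class $U$ spread over a set $X$ of almost linear size, which the walks from a single vertex cannot do. Finally, the triangles meeting $X$ produce many walks of length three from $X$ to $X$. This last observation comes from the asymmetric removal lemma for dense graphs of Gishboliner, Shapira and Wigderson \cite{GSW}.

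\subsection*{Structure of the paper}

Section 2 contains the removal lemma. In Section 3 we deduce Theorems \ref{girth} and \ref{odd} and bound the number of hypergraphs of given girth. Theorem \ref{cliques} is proved in Section 4, and Section 5 contains remarks and open problems. Implicit constants depend only on the fixed cycle lengths and on $k$ and $r$. The length of a walk is its number of edges, and walks are counted with a direction.

\section{Forbidding an even cycle}

Fix $l\ge2$ and $g\ge3$. We say that a graph is \textit{nearly $C_{2l}$-free} if each edge $e$ can be assigned a set $S_e$ of at most $g$ vertices, disjoint from $e$, such that every $C_{2l}$ containing $e$ meets $S_e$. This property passes to subgraphs. A $C_{2l}$-free graph has it with $S_e=\emptyset$.

\begin{thm}\label{main}
Let $m=g+2j$, where $j\ge l/2$ is an integer and $m>2l$. There is $c>0$ such that the following holds for large $n$ and $(\log n)^{-c}\le\varepsilon\le1/2$. If a nearly $C_{2l}$-free graph on $n$ vertices contains at least $\varepsilon n^{1+1/l}$ edge-disjoint copies of $C_g$, then it contains at least $\varepsilon^{1/c}n^{m/l}$ copies of $C_m$.
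\end{thm}

Note that $n^{m/l}$ is the order of the number of copies of $C_m$ in a random graph with $n^{1+1/l}$ edges.

\subsection{Counting edges and walks}

\begin{lemma}\label{edges}
In a nearly $C_{2l}$-free graph on $n$ vertices, any $b$ vertices are incident to $O(nb^{1/l})$ edges.
\end{lemma}

\begin{proof}
Consider a subgraph on $N$ vertices. Choose a uniformly random subset $W$ of the vertices, and keep the edges $e\subseteq W$ with $S_e\cap W=\emptyset$. Each edge is kept with probability at least $2^{-g-2}$, and the kept edges contain no $C_{2l}$. By the theorem of Bondy and Simonovits \cite{BS} that $ex(N,C_{2l})=O(N^{1+1/l})$, the subgraph has $O(N^{1+1/l})$ edges.

Now cover the vertex set by $\lceil n/b\rceil$ sets of size at most $b$, and apply this bound to the union of each of them with the given $b$ vertices.
\end{proof}

The next lemma uses the method of good paths, which goes back to Faudree and Simonovits \cite{FS} and was developed by Conlon, Janzer and Lee \cite{CJL}. It is important for us that part (b) saves a full factor of $D$.

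\begin{lemma}\label{good}
Let $G$ be a nearly $C_{2l}$-free graph with $n$ vertices and maximum degree at most $D$, where $D\geq 1$. There is a family of paths of length at most $l$, called \emph{good}, which is closed under reversal and taking subpaths, such that the following hold for $1\le a\le l$.
\begin{enumerate}
\item[(a)] Any two vertices are joined by $O(1)$ good paths of length $a$.
\item[(b)] All but $O(nD^{a-1})$ walks of length $a$ are good paths.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a walk \textit{clean} if it is a path and avoids $S_e$ for each of its edges $e$. There are $O(nD^{a-1})$ walks of length $a$ that are not clean. Indeed, such a walk can be built vertex by vertex so that at one step the new vertex must be an earlier vertex or lie in $S_e$ for an earlier edge $e$.

Let $t=2l+g+1$. A pair of vertices is \textit{$a$-rich} if it is joined by $t$ internally disjoint paths of length $a$. A clean path is \textit{good} if for no $a\ge2$ does it have a subpath of length $a$ (possibly itself) with $a$-rich ends.

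We prove (a) by induction on $a$, the case $a=1$ being trivial. If $u$ and $w$ are joined by a good path of length $a$, then they are not $a$-rich. The inner vertices of a maximal family of internally disjoint $u$--$w$ paths of length $a$ thus form a set of fewer than $ta$ vertices meeting every such path. Each good $u$--$w$ path of length $a$ splits at one of these vertices into two shorter good paths, and (a) follows.

Call a clean path \textit{critical} if it is not good but all its proper subpaths are. The ends of a critical path of length $a$ are $a$-rich. Every clean path that is not good contains a critical one. So for (b) it suffices to show that there are $O(nD^{a-1})$ critical paths of length $a$ for each $2\le a\le l$.

Write $l=pa+b$ with $p\ge1$ and $0\le b<a$, and let $a_1=\max\{b,1\}$ and $a_2=a-a_1\ge1$. Fix a vertex $z$. A \textit{leg of type $i$} is a good path of length $a_i$ starting at $z$. There are at most $D^{a_i}$ legs of type $i$, and by (a) any vertex other than $z$ lies on $O(D^{a_i-1})$ of them. Form an auxiliary bipartite graph by joining a leg of type 1 to a leg of type 2 if together they form a critical path of length $a$. It is enough to show that this graph has at most $2CD^{a-1}$ edges for a large constant $C$.

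Suppose not. Repeatedly delete legs of type $i$ with fewer than $CD^{a_{3-i}-1}$ neighbors, for $i=1,2$. At most $2CD^{a-1}$ edges are lost, so some edges remain. Pick a remaining leg $Q_0$ of type 1 and an edge $e$ of $Q_0$, and note that $Q_0$ avoids $S_e$. As $C$ is large, we can greedily find a path $Q_0,Q_1,\dots,Q_{2p}$ in the auxiliary graph such that these legs avoid $S_e$ and pairwise meet only in $z$. Let $w_i$ be the other end of $Q_i$. Each pair $w_{i-1},w_i$ is $a$-rich.

Let $q=2p$ if $b>0$, and $q=2p-1$ if $b=0$. We build a cycle from $Q_0$, $Q_q$ and a path of length $a$ between $w_{i-1}$ and $w_i$ for each $1\le i\le q$. Its length is $2b+2pa=2l$ in the first case and $a+(2p-1)a=2l$ in the second. By the choice of $t$, each connecting path can be chosen so that its interior avoids $S_e$ and the other vertices of the cycle. This gives a $C_{2l}$ containing $e$ and avoiding $S_e$, a contradiction.
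\end{proof}

For $m>2l$, we call a closed walk $v_0v_1\dots v_m$, where $v_m=v_0$, \textit{admissible} if both $v_0\dots v_l$ and $v_{m-l}\dots v_m$ are good paths.

\begin{lemma}\label{degenerate}
In the setting of Lemma \ref{good}, there are $O(nD^{m-l-1})$ admissible closed walks of length $m$ that are not cycles.
\end{lemma}

\begin{proof}
If $v_0\dots v_{m-l}$ repeats a vertex, then it can be chosen in $O(nD^{m-l-1})$ ways, and the remaining good path in $O(1)$ ways. The same holds if $v_l\dots v_m$ repeats a vertex.

Otherwise $v_p=v_{m-q}$ for some $1\le p,q\le l-1$, and by symmetry we may assume $p\le q$. Given $v_p$, there are at most $D^p$ choices for $v_0\dots v_p$, and then $O(1)$ choices for the good path $v_{m-q}\dots v_m$. So it suffices to show that the closed walk $v_p\dots v_{m-q}$ can be chosen in $O(nD^{m-l-p-1})$ ways.

If $p<q$, choose $v_l\dots v_{m-q}$ in at most $nD^{m-l-q}$ ways, and then the good path $v_p\dots v_l$ in $O(1)$ ways.

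If $p=q$, let $W=v_p\dots v_{l+1}$, which has length $l-p+1\le l$. If $W$ is good, choose $v_{l+1}\dots v_{m-p}$ in at most $nD^{m-l-p-1}$ ways, and then $W$ in $O(1)$ ways. If $W$ is not good, there are $O(nD^{l-p})$ choices for $W$, at most $D^{m-2l-1}$ for $v_{l+1}\dots v_{m-l}$, and $O(1)$ for the good path $v_{m-l}\dots v_{m-p}$. Each case gives the required bound.
\end{proof}

The following is essentially an argument from \cite{GSW}.

\begin{lemma}\label{return}
If a set $X$ of vertices in an $n$-vertex graph meets $N$ edge-disjoint copies of $C_g$, then at least $n(N/(2gn))^g$ walks of length $g$ have both ends in $X$.
\end{lemma}

\begin{proof}
Write each of the cycles as $x_0x_1\dots x_{g-1}x_0$ with $x_0\in X$. Whenever a vertex occurs in some position $i$ in at least one but fewer than $N/(2gn)$ remaining cycles, discard these cycles. This happens at most $gn$ times, so at least $N/2$ cycles remain.

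Consider the walks $y_0\dots y_g$ such that each $y_iy_{i+1}$ is the edge $x_ix_{i+1}$ of some remaining cycle, where $x_g=x_0$. Both their ends lie in $X$. As the cycles are edge-disjoint, there are at least $N/2$ choices for the first edge and at least $N/(2gn)$ choices for each later one.
\end{proof}

\subsection{Counting cycles}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: Controlling the degrees.} Let $b=\lfloor c_1\varepsilon^ln\rfloor$ for a small constant $c_1>0$, and put
$$D=\frac{\varepsilon n^{1+1/l}}{b}\ge n^{1/l},\qquad \delta=\frac{b}{4n}=\Theta(\varepsilon^l).$$
By Lemma \ref{edges}, the $b$ vertices of largest degree are incident to at most $\varepsilon n^{1+1/l}/2$ edges. Hence every other vertex has degree at most $D$. From the given edge-disjoint cycles discard those meeting these $b$ vertices. At least $\varepsilon n^{1+1/l}/2=2\delta nD$ cycles remain. Next, whenever a vertex lies in at least one but fewer than $\delta D$ remaining cycles, discard these cycles. At least $\delta nD$ cycles survive.

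Let $G$ be the union of the surviving cycles, on the original vertex set $V$, and let $V_0$ be its set of non-isolated vertices. Then $G$ has maximum degree at most $D$, so $|V_0|\ge\delta n$. Every vertex of $V_0$ lies in at least $\delta D$ surviving cycles.

For real functions on $V$ we use the inner product $\ip{f}{h}=\frac1n\sum_vf(v)h(v)$ and the norms $\|f\|_p$ with respect to the uniform probability measure. Let $T$ be the adjacency matrix of $G$ divided by $D$. It is symmetric and does not increase any of these norms. Apply Lemma \ref{good} to $G$, and let $R(v,w)$ be the number of good paths of length $l$ from $v$ to $w$, divided by $D^l$. The matrix $R$ is symmetric, and $0\le R\le T^l$ entrywise. By Lemma \ref{good} and since $D^l\ge n$, there is a constant $L\ge1$ such that every entry of $R$ is at most $L/n$ and the entries of $T^l-R$ sum to at most $Ln/D$. Thus for every $f$,
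\begin{equation}\label{norms}
\|Rf\|_\infty\le L\|f\|_1\qquad\text{and}\qquad\|(T^l-R)f\|_1\le\frac LD\|f\|_\infty.
\end{equation}

Let $s=m-2l\ge1$. For nonempty $U\subseteq V$ define
$$\mu_U=\frac{n}{|U|}1_U,\qquad r_U=R\mu_U,\qquad F(U)=\ip{r_U}{T^sr_U},$$
and write $r_v$ and $F(v)$ when $U=\{v\}$. Note that $0\le r_U\le L$, and that $r_U$ is the average of the functions $r_v$ over $v\in U$. The number of admissible closed walks of length $m$ is
\begin{equation}\label{trace}
D^m\operatorname{tr}(RT^sR)=D^m\cdot\frac1n\sum_{v\in V}F(v).
\end{equation}

\medskip\noindent
\textbf{Step 2: Large sets.} Put $\beta=\delta^{2j+1}/(8gL)$ and $\rho=\frac14\delta^{2j}(\beta/(2g))^g$. We claim that
\begin{equation}\label{large}
F(U)\ge\rho-2LD^{-1/2}\qquad\text{whenever } U\subseteq V_0\text{ and }|U|\ge nD^{-1/4}.
\end{equation}
Let $\mu=\mu_U$ and $z=(T^l-R)\mu$. We have $\|\mu\|_1=1$ and $\|\mu\|_\infty\le D^{1/4}$, so $\|z\|_1\le LD^{-3/4}$ by \eqref{norms}. Therefore
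\begin{equation}\label{error}
\ip{\mu}{T^m\mu}-F(U)=\ip{z}{T^s(T^l\mu+R\mu)}\le 2LD^{-1/2}.
\end{equation}

Let $\phi=T^j\mu$, a nonnegative function supported on $V_0$. All degrees in $V_0$ are at least $\delta D$, so $\|\phi\|_1\ge\delta^j$. On the other hand, as $2j\ge l$,
$$\|\phi\|_2^2=\ip{R\mu+z}{T^{2j-l}\mu}\le L+LD^{-1/2}\le2L.$$
Let $X=\{x:\phi(x)\ge\delta^j/2\}$. By the Cauchy--Schwarz inequality,
$$\delta^j/2\le\ip{\phi}{1_X}\le\sqrt{2L|X|/n},$$
so $|X|\ge\delta^{2j}n/(8L)$. Since $X\subseteq V_0$, it meets at least $|X|\delta D/g\ge\beta nD$ surviving cycles. Lemma \ref{return} now gives $\ip{1_X}{T^g1_X}\ge(\beta/(2g))^g$. As $m=g+2j$, we obtain
$$\ip{\mu}{T^m\mu}=\ip{\phi}{T^g\phi}\ge\frac{\delta^{2j}}4\ip{1_X}{T^g1_X}\ge\rho.$$
Together with \eqref{error}, this proves \eqref{large}.

\medskip\noindent
\textbf{Step 3: A partition.} Let $1/D\le\theta\le1/2$. We claim that $V_0$ can be partitioned into $\exp(O(\theta^{-3}))$ classes so that
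\begin{equation}\label{close}
|F(v)-F(U)|=O(\theta^{1/(2l)})\qquad\text{for every class $U$ and every $v\in U$.}
\end{equation}
The partition comes from the usual spectral approach to the weak regularity lemma of Frieze and Kannan \cite{FK}, applied to $R$.

The squares of the entries of $R$ sum to at most $L^2$, and hence so do the squares of its eigenvalues. All eigenvalues lie in $[-1,1]$, as the row sums of $R$ are at most $1$. Let $P$ be the orthogonal projection onto the span of the eigenvectors whose eigenvalues have absolute value at least $\theta$. This space has dimension at most $L^2/\theta^2$, so its ball of radius $L$ can be partitioned into at most $(1+4L/\theta)^{L^2/\theta^2}=\exp(O(\theta^{-3}))$ sets of diameter at most $\theta$. Classify the vertices $v\in V_0$ by the set containing $Pr_v$.

Let $v$ lie in the class $U$, and put $h=r_v-r_U$. Then $\|h\|_\infty\le L$ and $\|Ph\|_2\le\theta$, so $\|Rh\|_2\le\theta+\theta L$. Using \eqref{norms}, we get
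$$\|T^lh\|_2^2\le L\|T^lh\|_1\le L\left(\|Rh\|_2+L^2/D\right)=O(\theta).$$
H\"older's inequality in an eigenbasis of $T$ gives
$$\|Th\|_2\le\|T^lh\|_2^{1/l}\,\|h\|_2^{1-1/l}=O(\theta^{1/(2l)}).$$
Since $F(v)-F(U)=\ip{T^sh}{r_v+r_U}$ and $s\ge1$, this proves \eqref{close}.

\medskip\noindent
\textbf{Step 4: Conclusion.} Take $\theta=c_2\rho^{2l}$, where the constant $c_2>0$ is small enough that the error in \eqref{close} is at most $\rho/4$. Each of $\delta,\rho,\theta$ is at least a fixed power of $\varepsilon$. So if $c$ is small and $n$ is large, then $\theta^{-3}\le\sqrt{\log n}$, and all three numbers are $n^{-o(1)}$. In particular $\theta\geq 1/D$, and Step 3 gives $n^{o(1)}$ classes.

The classes with fewer than $nD^{-1/4}$ vertices contain at most $\delta n/2$ vertices in total. Each of the remaining vertices of $V_0$, of which there are at least $\delta n/2$, satisfies $F(v)\ge\rho/2$ by \eqref{large} and \eqref{close}. As $F$ is nonnegative, \eqref{trace} gives at least $\delta\rho D^m/4$ admissible closed walks. By Lemma \ref{degenerate}, only $O(nD^{m-l-1})=O(D^{m-1})$ of them are not cycles. Hence $G$ contains $\Omega(\delta\rho D^m)$ copies of $C_m$. This is at least $\varepsilon^{1/c}n^{m/l}$ if $c$ is small enough.
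\end{proof}

\begin{rem}
Taking $m=2l+1$ in Theorem \ref{main}, we see that all odd cycles of length at most $l+1$ in a $\{C_{2l},C_{2l+1}\}$-free graph can be destroyed by deleting $O(n^{1+1/l}/\log^cn)$ edges.
\end{rem}

\section{Forbidding an odd cycle}

\subsection{Counting edge-disjoint cycles}

\begin{proof}[Proof of Theorem \ref{odd}]
Let $m=g+2l-2$, and let $G$ be the union of a family of edge-disjoint copies of $C_g$ in a $C_m$-free graph. For an edge $e$ of $G$, let $S_e$ consist of the other $g-2$ vertices of the member of the family containing $e$. If a $C_{2l}$ contained $e$ and avoided $S_e$, then replacing $e$ by the path through $S_e$ would give a cycle of length $(2l-1)+(g-1)=m$. Thus $G$ is nearly $C_{2l}$-free.

We have $j=l-1\ge l/2$ and $m>2l$, so Theorem \ref{main} applies. As $G$ contains no $C_m$, the family has fewer than $n^{1+1/l}/\log^cn$ members when $n$ is large. For the last statement, take $g=3$ and delete the edges of a maximal family of edge-disjoint triangles.
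\end{proof}

\subsection{Hypergraphs of large girth}

The \textit{shadow} of a hypergraph is the graph formed by the pairs contained in its hyperedges.

\begin{proof}[Proof of Theorem \ref{girth}]
Take an $r$-uniform hypergraph of girth greater than $2l+1$. Any two hyperedges share at most one vertex. So replacing each hyperedge by three of its vertices gives a $3$-uniform hypergraph with the same number of hyperedges and girth greater than $2l+1$.

Any set of at most $2l+1$ of these triples contains no Berge cycle, so its incidence graph is a forest and every cycle in its shadow lies inside one triple. Consequently, the only cycles of length at most $2l+1$ in the whole shadow are the triples themselves. These form edge-disjoint triangles in a $C_{2l+1}$-free graph, and Theorem \ref{odd} applies.
\end{proof}

Let $f_r(n,v,e)$ be the Brown--Erd\H os--S\'os function, the largest size of an $n$-vertex $r$-uniform hypergraph in which no $v$ vertices span $e$ hyperedges. It is shown in \cite{CFSZ} that $f_r(n,(r-1)e,e)=h_r(n,e)$ for large $n$. Hence, for all $r\ge3$ and all odd $e\ge5$,
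$$f_r(n,(r-1)e,e)=o(n^{1+2/(e-1)}).$$
We also obtain the following, whose case $l=2$ was proved in \cite{CFSZ}.

\begin{cor}
For $r\ge3$ and $l\ge2$, there are $2^{o(n^{1+1/l})}$ $r$-uniform hypergraphs on $\{1,\dots,n\}$ with girth greater than $2l+1$.
\end{cor}

\begin{proof}
Morris and Saxton \cite{MS} proved that for every $\eta>0$ there is $C$ with the following property. For large $n$ there is a collection of at most $2^{\eta n^{1+1/l}}$ graphs on $\{1,\dots,n\}$, each with at most $Cn^{1+1/l}$ edges, such that every $C_{2l}$-free graph on this vertex set is contained in one of them. It follows that the number of $C_{2l}$-free graphs with $O(n^{1+1/l}/\log^c n)$ edges is $2^{o(n^{1+1/l})}$.

Let $H$ have girth greater than $2l+1$, and write each hyperedge as $v_1<\dots<v_r$. For $3\le i\le r$, let $H_i$ consist of the triples $v_1v_2v_i$. A hyperedge is identified by its pair $v_1v_2$, so $H_3,\dots,H_r$ determine $H$. By the previous proof, $H_i$ is the set of triangles of its shadow, and this shadow is $C_{2l}$-free with $O(n^{1+1/l}/\log^cn)$ edges. The bound follows.
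\end{proof}

\section{Forbidding disjoint odd cycles}

We first count large cliques when a single cycle is forbidden.

\begin{prop}\label{single}
If $l\ge2$ and $r\ge l+2$, then $ex(n,K_r,C_{2l+1})=O(n^{1+1/l}/\log^cn)$ for some $c=c(l)>0$.
\end{prop}

\begin{proof}
Let $G$ be $C_{2l+1}$-free. We may assume $r\le2l$, as otherwise $G$ contains no $K_r$. We claim that each edge lies in $O(1)$ copies of $K_r$.

Otherwise the sunflower lemma of Erd\H os and Rado \cite{ER} gives $r$ copies of $K_r$ whose pairwise intersections all equal the same set $\{a_1,\dots,a_t\}$, where $2\le t\le r-1$. Arrange $a_1,\dots,a_t$ cyclically. Between $a_i$ and $a_{i+1}$ we can insert any number, from $0$ to $r-t$, of the other vertices of the $i$th copy. This produces cycles of all lengths from $\max\{3,t\}$ to $t(r-t+1)$. Since $t(r-t+1)\ge2(r-1)>2l+1$, one of them is a $C_{2l+1}$, a contradiction.

By the claim, we can greedily select a constant proportion of the copies of $K_r$ so that they are pairwise edge-disjoint. Take a triangle from each and apply Theorem \ref{odd}.
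\end{proof}

\begin{proof}[Proof of Theorem \ref{cliques}]
For (a) we use the canonical partition of \cite{GMV}. Let $G$ be $kC_{2l+1}$-free, and let $Y$ be the vertex set of a largest family of vertex-disjoint copies of $C_{2l+1}$. Then $|Y|=O(1)$ and $G-Y$ is $C_{2l+1}$-free. It suffices to fix $X\subseteq Y$ and count the copies of $K_r$ that meet $Y$ exactly in $X$.

If $|X|\le k-1$, each such copy has $r-|X|\ge l+2$ vertices in $G-Y$, and we are done by Proposition \ref{single}. If $|X|\ge k$, let $G_X$ be the subgraph of $G-Y$ induced by the common neighbors of $X$. It has no path on $2lk$ vertices. Otherwise we could cut this path into $k$ paths on $2l$ vertices and close each of them with its own vertex of $X$, obtaining $kC_{2l+1}$. So every nonempty subgraph of $G_X$ has a vertex of degree less than $2lk$, and $G_X$ contains only $O(n)$ cliques.

For (b), the upper bound is Theorem \ref{gmv}. For the lower bound we extend the construction of \cite{BG,GLi}. By assumption there is a bipartite graph with at most $n/(2l)$ vertices, $\Omega(n^{1+1/l})$ edges and girth greater than $2l+1$. Replace every vertex in one of its classes by a clique of size $r-k\le l$, all of whose vertices inherit its neighbors. Each original edge becomes a $K_{r-k+1}$.

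Suppose the new graph contains a $C_{2l+1}$. It comes from at most $2l+1$ original vertices, and these induce a tree. A vertex that was not replaced still separates the branches of this tree. Hence the cycle meets only one of the new cliques. Its vertices outside that clique are pairwise non-adjacent, so its length is at most $2(r-k)\le2l$, a contradiction. Adding $k-1$ vertices adjacent to all other vertices gives a $kC_{2l+1}$-free graph with $\Omega(n^{1+1/l})$ copies of $K_r$.
\end{proof}

\section{Concluding remarks and open problems}

$\bullet$ The main remaining question is whether the logarithm in Theorem \ref{girth} can be replaced by a power of $n$. All losses in our proof are polynomial in $\varepsilon$, except for the number of classes in Step 3.

A power can be saved in the analogous problem for linear codes, where \eqref{moore} corresponds to the sphere packing bound; see \cite{HTT} for this connection when $l=2$. The proof is an adaptation of the argument of Croot, Lev and Pach \cite{CLP} and Ellenberg and Gijswijt \cite{EG}, which is the case $l=1$.

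\begin{prop}
Let $q\ge3$ be a prime power and $l\ge1$. There is $c>0$ such that if any at most $2l+1$ distinct vectors of $A\subseteq\mathbb F_q^d$ are linearly independent, then $|A|=O_{q,l}(q^{(1/l-c)d})$.
\end{prop}

\begin{proof}
Take disjoint subsets $A_1,\dots,A_l$ of $A$ of size $N=\lfloor|A|/l\rfloor$. We may assume $N\ge2q^{d/(2l)}$. We work with polynomials in $d$ variables of degree less than $q$ in each variable, and let $M(t)$ be the number of such monomials of total degree at most $t$. Choose $\gamma=\gamma(q,l)\in(0,1)$ with $M(\gamma d)\le q^{d/(2l)}$.

The polynomials of degree at most $(q-1-\gamma)d$ that vanish outside $A_l$ form a space of dimension at least $N-M(\gamma d)\ge N/2$. So one of them, say $f$, is nonzero at $N/2$ or more points of $A_l$. Fix $\lambda\in\mathbb F_q\setminus\{0,1\}$, and consider the matrix indexed by $a,b\in A_1\times\dots\times A_l$ with entries
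$$f\Big(\sum_{i<l}(a_i-b_i)+\lambda a_l+(1-\lambda)b_l\Big).$$
By linear independence, the argument of $f$ lies in $A_l$ only if $a=b$, and then it equals $a_l$. So the matrix is diagonal of rank at least $N^l/2$.

On the other hand, every monomial of $f(x+y)$ has degree at most $(q-1-\gamma)d/2$ in $x$ or in $y$. Hence the rank is at most $2M((q-1-\gamma)d/2)$, which is at most $2q^d\exp(-\gamma^2d/(2q^2))$ by Hoeffding's inequality. Comparing the two bounds completes the proof.
\end{proof}

\noindent
$\bullet$ We close with two further questions.

\medskip
$\circ$ Is $h_r(n,2l)=o(n^{1+1/l})$ when $r$ or $l$ is large? Our proof needs $m>2l$ in Step 3, and the answer is negative for $r=3$, $l=2$ by \cite{LV}.

\smallskip
$\circ$ Can the assumption $j\ge l/2$ in Theorem \ref{main} be weakened to $j\ge1$?

\begin{thebibliography}{99}
\small

\bibitem{AS} N. Alon, C. Shikhelman, Many $T$ copies in $H$-free graphs, \textit{J. Combin. Theory Ser. B} 121 (2016), 146--172.

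\bibitem{Ben} C. T. Benson, Minimal regular graphs of girths eight and twelve, \textit{Canad. J. Math.} 18 (1966), 1091--1094.

\bibitem{BG} B. Bollob\'as, E. Gy\H ori, Pentagons vs.\ triangles, \textit{Discrete Math.} 308 (2008), 4332--4336.

\bibitem{BS} J. A. Bondy, M. Simonovits, Cycles of even length in graphs, \textit{J. Combin. Theory Ser. B} 16 (1974), 97--105.

\bibitem{CFSZ} D. Conlon, J. Fox, B. Sudakov, Y. Zhao, The regularity method for graphs with few 4-cycles, \textit{J. London Math. Soc.} 104 (2021), 2376--2401.

\bibitem{CJL} D. Conlon, O. Janzer, J. Lee, More on the extremal number of subdivisions, \textit{Combinatorica} 41 (2021), 465--494.

\bibitem{CLP} E. Croot, V. Lev, P. P. Pach, Progression-free sets in $\mathbb Z_4^n$ are exponentially small, \textit{Ann. of Math.} 185 (2017), 331--337.

\bibitem{CGZZ} Q. Cui, E. Gy\H ori, C. Zhang, X. Zhu, The maximum number of triangles in a graph without pentagons, arXiv:2611.33685.

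\bibitem{EG} J. Ellenberg, D. Gijswijt, On large subsets of $\mathbb F_q^n$ with no three-term arithmetic progression, \textit{Ann. of Math.} 185 (2017), 339--343.

\bibitem{ER} P. Erd\H os, R. Rado, Intersection theorems for systems of sets, \textit{J. London Math. Soc.} 35 (1960), 85--90.

\bibitem{FS} R. Faudree, M. Simonovits, On a class of degenerate extremal graph problems, \textit{Combinatorica} 3 (1983), 83--93.

\bibitem{FK} A. Frieze, R. Kannan, Quick approximation to matrices and applications, \textit{Combinatorica} 19 (1999), 175--220.

\bibitem{FSsurvey} Z. F\"uredi, M. Simonovits, The history of degenerate (bipartite) extremal graph problems, in: \textit{Erd\H os Centennial}, Springer, 2013, 169--264.

\bibitem{GMV} D. Gerbner, A. Methuku, M. Vizer, Generalized Tur\'an problems for disjoint copies of graphs, \textit{Discrete Math.} 342 (2019), 3130--3141.

\bibitem{GSW} L. Gishboliner, A. Shapira, Y. Wigderson, An efficient asymmetric removal lemma and its limitations, \textit{Forum Math. Sigma} 13 (2025).

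\bibitem{GLe} E. Gy\H ori, N. Lemons, Hypergraphs with no cycle of a given length, \textit{Combin. Probab. Comput.} 21 (2012), 193--201.

\bibitem{GLi} E. Gy\H ori, H. Li, The maximum number of triangles in $C_{2k+1}$-free graphs, \textit{Combin. Probab. Comput.} 21 (2012), 187--191.

\bibitem{HTT} K. Haymaker, M. Tait, C. Timmons, Hypergraphs of girth 5 and 6 and coding theory, preprint, 2024.

\bibitem{LV} F. Lazebnik, J. Verstra\"ete, On hypergraphs of girth five, \textit{Electron. J. Combin.} 10 (2003), R25.

\bibitem{MS} R. Morris, D. Saxton, The number of $C_{2\ell}$-free graphs, \textit{Adv. Math.} 298 (2016), 534--580.

\bibitem{RSz} I. Z. Ruzsa, E. Szemer\'edi, Triple systems with no six points carrying three triangles, \textit{Colloq. Math. Soc. J\'anos Bolyai} 18 (1978), 939--945.

\bibitem{SV} S. Spiro, J. Verstra\"ete, Counting hypergraphs with large girth, \textit{J. Graph Theory} 100 (2022), 543--558.

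\end{thebibliography}

\end{document}
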